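\documentclass[a4paper, 12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Ktop}{K_{\mathrm{top}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\rk}{rk}

\title[Integral Hodge classes on varieties of $K3^{[n]}$ type]{The failure of the integral Hodge conjecture for varieties of $K3^{[n]}$ type}
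\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Integral Hodge conjecture, hyperk\"ahler manifold, moduli of sheaves, Steenrod square}
\subjclass[2020]{Primary: 14C30; Secondary: 14J42, 14C25, 14D20}

\begin{abstract}
We show that for every $n\geqslant 5$ there are projective hyperk\"ahler manifolds of $K3^{[n]}$ type which violate the integral Hodge conjecture. If $n$ is odd, this happens in codimension two for the very general member of infinitely many locally complete polarized families, and the offending class is an explicit combination of the second Chern class and the Beauville--Bogomolov class. For moduli spaces of stable sheaves on a very general $K3$ surface, of dimension at least $8$, we compute the group of integral Hodge classes of degree four modulo algebraic classes. It is $\ZZ/2$ if the divisibility of the Mukai vector is a multiple of $4$, and zero otherwise. This yields a counterexample defined over $\QQ$. Finally, for all $n\geqslant 6$, we construct counterexamples in codimension three with complex multiplication.
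\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A hyperk\"ahler manifold is of \emph{$K3^{[n]}$ type} if it is a deformation of the Hilbert scheme of $n$ points on a $K3$ surface. This class contains the smooth projective moduli spaces of stable sheaves on $K3$ surfaces, and its topology is well understood. In particular, the integral cohomology is torsion free and lives in even degrees \cite{Mar07}. Much less is known about which integral classes come from algebraic cycles.

For a smooth projective variety $X$, let $Z^{2k}(X)$ denote the group of Hodge classes in $H^{2k}(X,\ZZ)$ modulo the classes of cycles of codimension $k$. The integral Hodge conjecture is the statement that these groups vanish. It is false in general \cite{AH62, Kol92}. For varieties of $K3^{[n]}$ type, however, the known results are positive. The most general one, due to Mongardi and Ottem \cite{MO20}, says that the conjecture always holds for curve classes. Moreover, the topological obstructions of Atiyah and Hirzebruch vanish in every degree, since there is no torsion.

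We prove here that the conjecture nevertheless fails for this deformation type, and that on moduli spaces of sheaves the failure in codimension two is governed by the obstruction to the existence of a universal sheaf.

\subsection{The main results}

In its shortest form, our result reads as follows.

\begin{theorem}\label{thm:intro-all}
For every $n\geqslant 5$ there is a projective hyperk\"ahler manifold of $K3^{[n]}$ type for which the integral Hodge conjecture is false.
\end{theorem}

The precise statements require some notation. Let $X$ be projective of $K3^{[n]}$ type, $n\geqslant 2$. The inverse of the Beauville--Bogomolov form is a tensor in $H^2(X,\QQ)^{\otimes 2}$, and we write $q_X\in H^4(X,\QQ)$ for its image under cup product. The Hodge class
\[
\gamma_X=(n-1)\,q_X-\tfrac12\,c_2(X)
\]
is integral (Lemma \ref{lem:gamma}). The form also embeds $H^2(X,\ZZ)$ in $H_2(X,\ZZ)$, with cyclic quotient of order $2n-2$. We let $m(X)$ be the index in $H_2(X,\ZZ)$ of the subgroup generated by $H^2(X,\ZZ)$ and by the Hodge classes of $H_2(X,\ZZ)$. Thus $m(X)$ divides $2n-2$. Lastly, we call $X$ \emph{Hodge general} if its Picard number is at most $10$ and the only endomorphisms of its rational transcendental Hodge structure are the scalars.

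\begin{theorem}\label{thm:intro-two}
Let $n\geqslant 5$, and assume that $X$ is Hodge general and that $4$ divides $m(X)$. Then $\gamma_X$ is not algebraic. It is not even congruent modulo $2$ to an algebraic class.
\end{theorem}

This is Theorem \ref{thm:two} below. Recall that the divisibility of a primitive class $h\in H^2(X,\ZZ)$ is the positive generator of $(h,H^2(X,\ZZ))$. Polarizations of divisibility one exist in every positive even degree.

\begin{corollary}\label{cor:intro-general}
Let $n\geqslant 5$ be odd, and let $(X,h)$ be very general in a component of the moduli space of polarized varieties of $K3^{[n]}$ type. If the divisibility of $h$ divides $(n-1)/2$, then $Z^4(X)\neq 0$.
\end{corollary}

For moduli spaces of sheaves the condition on $m(X)$ is sharp. If $M$ parametrizes stable sheaves with Mukai vector $v$, then $m(M)$ is the greatest common divisor of the numbers $(v,x)$, where $x$ runs over the algebraic Mukai vectors. In Theorem \ref{thm:moduli} we prove:

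\begin{theorem}\label{thm:intro-moduli}
Let $S$ be a projective $K3$ surface of Picard number at most $9$, whose rational transcendental Hodge structure has only scalar endomorphisms. Let $M$ be a moduli space of stable sheaves on $S$, with primitive Mukai vector and generic polarization, of dimension at least $8$. Then
\[
Z^4(M)\cong\begin{cases}\ZZ/2 & \text{if $4$ divides $m(M)$},\\ 0&\text{otherwise.}\end{cases}
\]
\end{theorem}

The smallest example has dimension $10$. It is the relative compactified Jacobian of degree $4$ of the hyperplane sections of an intersection of three quadrics in $\PP^5$, and it can be defined over $\QQ$ (Corollary \ref{cor:overQ}).

If $n$ is even, then $4$ never divides $m(X)$. To complete the proof of Theorem \ref{thm:intro-all} we pass to codimension three and to special Hodge structures (Theorem \ref{thm:three}).

\begin{theorem}\label{thm:intro-three}
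For every $n\geqslant 6$ there is a projective variety $X$ of $K3^{[n]}$ type, of Picard number $15$, with $Z^6(X)\neq 0$.
\end{theorem}

Both counterexamples rest on the same mechanism. If a class $y$ is algebraic, then its Steenrod square $\Sq^2y$ is the reduction of an integral Hodge class. To test this condition, we present the cohomology of $X$ as a quotient of the kernel of a derivation $D$ on a polynomial ring $R$. The ring $R$ consists of formal Chern classes of a universal sheaf, and $D$ records the effect of tensoring that sheaf with a line bundle. On $R$, the square $\Sq^2$ lifts to a derivation $L$ which preserves Hodge classes, but $L$ does not commute with $D$. The commutator shows that, for $y$ algebraic of codimension $k$, the equation $Df=ky$ has an integral solution which is, up to a few relations, a Hodge class. We rule out such solutions by comparing coefficients.

We do not decide the conjecture for $n\leqslant 4$, nor for very general polarized varieties when $n$ is even.

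\subsection{Related work}

Besides the theorem of Mongardi and Ottem, there is a result of Shen \cite{She16}, who proved the integral Hodge conjecture in degree four for the variety of lines on a very general cubic fourfold. To our knowledge, no counterexample of $K3^{[n]}$ type has appeared before. Among other varieties of Kodaira dimension zero, the conjecture holds for Calabi--Yau threefolds by Voisin \cite{Voi06}. It fails for certain products of an Enriques surface and an elliptic curve by Benoist and Ottem \cite{BO20}, and for abelian varieties by Engel, de Gaay Fortman and Schreieder \cite{EGFS25}.

That Steenrod operations preserve algebraic classes is a theorem of Kawai \cite{Kaw77}. The idea of detecting a non-algebraic class by showing that an even Steenrod operation does not send it to the reduction of a Hodge class is taken from Benoist \cite{Ben22}. Brauer classes have been linked to the integral Hodge conjecture in a different way by Hotchkiss \cite{Hot22}, whose counterexamples are Severi--Brauer varieties.

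Our description of the cohomology relies on Markman's theorems on integral generators and on monodromy \cite{Mar07, Mar08}. The integral structure of $H^4$ was studied in \cite{Mar10}. The relation between $q_X$, $c_2(X)$ and the universal sheaf is found in \cite{Mar20}, where it is also shown that $q_X$ is algebraic with rational coefficients. Thus a multiple of $\gamma_X$ is always algebraic. The derivations $D$ and $L$ are familiar from the Virasoro constraints for moduli of sheaves, see Bojko, Lim and Moreira \cite{BLM24}. We use only their commutator, and not the constraints.

\subsection{Organization of the paper}

Section \ref{sec:review} collects the known results that we need. In Section \ref{sec:ring} we introduce the ring $R$, compare it to the cohomology of $X$, and derive the obstruction to algebraicity. Theorem \ref{thm:intro-two} and its corollary are proved in Section \ref{sec:two}. In Section \ref{sec:moduli} we construct cycles on moduli spaces of sheaves and obtain Theorem \ref{thm:intro-moduli}. Section \ref{sec:three} contains the proof of Theorem \ref{thm:intro-three}.

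\subsection{Convention}

We work over $\CC$, except in Corollary \ref{cor:overQ}. All Hodge structures are Tate twisted to weight zero, and $\Hdg(V)$ is the group of Hodge classes in $V$. We write $\ZZ_{(2)}$ for the localization of $\ZZ$ at $2$ and $\ZZ_2$ for the $2$-adic integers. Throughout, $n\geqslant 2$ and $r=2n-2$.

\section{Review of moduli spaces and their deformations}\label{sec:review}

\subsection{Universal classes}\label{subsec:universal}

Let $S$ be a projective $K3$ surface, and let $\Lambda=\Ktop(S)$, with the pairing $(x,y)=-\chi(x^\vee\otimes y)$. This is an even unimodular lattice of rank $24$, which we identify with $H^*(S,\ZZ)$ through the Mukai vector. We denote by $\{x_l\}$ a basis of $\Lambda$ and by $\{x_l^*\}$ the dual basis.

Let $v\in\Lambda$ be the Mukai vector of a stable sheaf, primitive and with $(v,v)=r$. We assume that the polarization $H$ is generic, in the sense that all semistable sheaves with Mukai vector $v$ are stable, and we write $M=M_H(v)$ for the moduli space. The Hilbert scheme $S^{[n]}$ is the case $v=(1,0,1-n)$.

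There is a universal sheaf $\cE$ on $S\times M$, twisted by a Brauer class $\alpha$ on $M$. By \cite{Mar07} the class $\alpha$ is topologically trivial. The choice of an $\alpha$-twisted topological line bundle therefore turns $\cE$ into a class $e\in\Ktop(S\times M)$, unique up to a topological line bundle on $M$. With $\pi\colon S\times M\to M$ the projection, we put
\[
e_x=-\pi_!(x^\vee\otimes e)\in\Ktop(M),\qquad x\in\Lambda .
\]
This class is additive in $x$ and has rank $(x,v)$.

\begin{theorem}\label{thm:known}
The following holds.
\begin{enumerate}
\item[(i)] {\rm (\cite{OG97, Yos01}, see \cite[Theorem 1.7]{Mar08})} The variety $M$ is of $K3^{[n]}$ type, and $x\mapsto c_1(e_x)$ is a Hodge isometry $v^\perp\to H^2(M,\ZZ)$.
\item[(ii)] {\rm (\cite[Theorem 1]{Mar07})} The ring $H^*(M,\ZZ)$ is torsion free, and it is generated by the Chern classes of the $e_x$.
\item[(iii)] {\rm (\cite[Theorem 1.2]{Mar08})} For every isometry $g$ of $\Lambda$ fixing $v$, there are a graded ring automorphism $\mu_g$ of $H^*(M,\ZZ)$ and a topological line bundle $\ell$ on $M$ such that $\mu_g(\ch(e_x))=\ch(e_{gx})\ch(\ell)$ for all $x$.
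\end{enumerate}
\end{theorem}

We add two standard remarks. First, the tangent bundle of $M$ is the relative $\mathscr{E}xt^1$ of $\cE$ with itself, while the relative $\mathscr{E}xt^0$ and $\mathscr{E}xt^2$ are trivial line bundles. Hence
\begin{equation}\label{eq:tangent}
\ch(T_M)=2+\sum_l \ch(e_{x_l}^\vee)\,\ch(e_{x_l^*}).
\end{equation}
Second, there is a class $B\in H^2(M,\QQ)$ such that
\begin{equation}\label{eq:Bfield}
\ch(e)\exp(-B)\quad\text{is a Hodge class on } S\times M.
\end{equation}
Indeed, take an $\alpha$-twisted vector bundle of rank $j>0$ on $M$, let $V$ be its topological untwisting, and put $B=c_1(V)/j$. The classes $e\otimes V^\vee$ and $(V^\vee)^{\otimes j}\otimes\det V$ are algebraic. So $\ch(e)\ch(V^\vee)$ and $\ch(V^\vee)\exp(B)$ are Hodge classes, and so is their quotient.

\subsection{Deformations}\label{subsec:deformations}

Let $X$ be projective of $K3^{[n]}$ type. We choose a moduli space $M$ as above, for instance $S^{[n]}$, and identify $H^*(X,\ZZ)$ with $H^*(M,\ZZ)$ by a parallel transport. If $X$ is itself a moduli space, we take $M=X$ and the identity. Then $H^2(X,\ZZ)=v^\perp$, and we extend the Hodge structure of $X$ to $\Lambda$ by declaring $v$ to be a Hodge class. We put
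\[
N=\Hdg(\Lambda),\qquad T=N^\perp .
\]
Thus $T$ is the transcendental lattice of $X$, and $\Lambda_\QQ=N_\QQ\oplus T_\QQ$.

\begin{lemma}\label{lem:lattice}
We have $(N,v)=m(X)\ZZ$. If the Picard number of $X$ is at most $10$, then the integers $(t,t')$, for $t,t'\in T$, have no common prime factor.
\end{lemma}

\begin{proof}
Since $\Lambda$ is unimodular, $H_2(X,\ZZ)=\Lambda/\ZZ v$, and its Hodge classes form the subgroup $N/\ZZ v$. Pairing with $v$ identifies $\Lambda/(N+v^\perp)$ with $\ZZ/(N,v)$, which is the first claim. If a prime divides the form on $T$, then the discriminant group of $T$ needs $\rk T\geqslant 13$ generators. But it is isomorphic to the discriminant group of $N$, and $\rk N\leqslant 11$.
\end{proof}

We shall use the following result of Looijenga--Lunts and Verbitsky \cite{LL97, Ver96}; see also \cite[Section 2]{GKLR22}. By the Weil operator of a Hodge structure we mean the operator acting by $p-q$ in type $(p,q)$.

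\begin{theorem}\label{thm:LLV}
Let $X$ be a hyperk\"ahler manifold. The action of $\so(H^2(X,\QQ))$ on $H^2(X,\QQ)$ extends to a degree preserving action $\varrho$ on $H^*(X,\QQ)$, whose image is determined by the graded ring $H^*(X,\QQ)$. If $W$ is the Weil operator of $H^2(X)$, then $\varrho(W)$ is the Weil operator of $H^*(X)$.
\end{theorem}

We also need two cases of Zarhin's theorem \cite{Zar83}. If the endomorphism field of $T_\QQ$ is $\QQ$, then the Hodge group of $T_\QQ$ is $\mathrm{SO}(T_\QQ)$. If it is a CM field $E$ with $\dim_E T_\QQ=1$, then the Hodge group is the torus $\{a\in E^\times\mid a\bar a=1\}$. In either case, the Hodge classes in any tensor construction on $T_\QQ$ are the invariants of this group.

\section{The ring of universal classes}\label{sec:ring}

\subsection{Two derivations}

Let $R_\QQ$ be the symmetric algebra on $\bigoplus_{k\geqslant 1}\Lambda_\QQ$, where the $k$-th summand has degree $k$. We write $\ch_k(x)$ for the copy of $x$ in this summand, and we put $\ch_0(x)=(x,v)$. The elements $c_k(x)$ are defined from the $\ch_j(x)$, $j\geqslant1$, by the usual formulas for Chern classes.

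Let $R=\bigoplus_k R_k$ be the subring generated by the $c_k(x)$ with $x\in\Lambda$. As $c(x+y)=c(x)c(y)$, it is the polynomial ring over $\ZZ$ on the $c_k(x_l)$, for any basis $\{x_l\}$. In the same way, $R\otimes\ZZ_2$ is the polynomial ring on the Chern classes of any basis of $\Lambda\otimes\ZZ_2$. Each $R_k$ inherits a Hodge structure from $\Lambda$.

We define derivations $D$ and $L$ of $R_\QQ$ by
\[
D\ch_k(x)=\ch_{k-1}(x),\qquad L\ch_k(x)=k(k+1)\ch_{k+1}(x)\qquad(k\geqslant 1).
\]
They commute with the action of $\so(v^\perp_\QQ)$, and in particular they preserve Hodge classes. We write $R^D$ for the kernel of $D$ in $R$. We also fix $x_0\in\Lambda$ with $(x_0,v)=1$ and put $\theta=c_1(x_0)$, so that $D\theta=1$.

\begin{lemma}\label{lem:derivations}
The following holds.
\begin{enumerate}
\item[(i)] The operators $D^j/j!$ and $L$ preserve $R$, and
\[
Lc_k(x)=c_1(x)c_k(x)-(k+1)c_{k+1}(x).
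\]
\item[(ii)] On $R_k$ we have $DL-LD=2k$.
\item[(iii)] $R$ is the polynomial ring $R^D[\theta]$. In particular, $R^D\cong R/(\theta)$ is a polynomial ring with $23$ generators of degree one and $24$ generators of each higher degree.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring homomorphism $\exp(sD)$ sends $\ch(x)$ to $\ch(x)\exp(s)$. By the formula for the Chern classes of a tensor product with a line bundle,
\[
\exp(sD)\,c_k(x)=\sum_{j=0}^k\binom{(x,v)-j}{k-j}c_j(x)\,s^{k-j}\in R[s].
\]
The derivation $L$ sends each formal Chern root to its square, which gives the formula for $Lc_k(x)$. This proves (i). Both sides of (ii) define derivations, and on $\ch_k(x)$ the left side is multiplication by $k(k+1)-(k-1)k=2k$.

For (iii), let $p\colon R\to R$ be $\exp(sD)$ followed by the substitution $s=-\theta$. Since $D\theta=1$, this is a retraction onto $R^D$ which kills $\theta$, and every $f\in R$ has the unique expansion $f=\sum_j p(D^jf/j!)\,\theta^j$ with coefficients in $R^D$.
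\end{proof}

\subsection{Comparison to cohomology}

As $e_{x_0}$ has rank one, we can normalize $e$ so that $c_1(e_{x_0})=0$. Let
\[
\Phi\colon R\longrightarrow H^*(M,\ZZ)=H^*(X,\ZZ),\qquad c_k(x)\longmapsto c_k(e_x).
\]
Then $\Phi(\theta)=0$. Since $\exp(sD)$ is the identity on $R^D$, the restriction of $\Phi$ to $R^D$ does not change if $\ch(e)$ is multiplied by the exponential of a class in $H^2(M,\QQ)$.

\begin{proposition}\label{prop:Phi}
The following holds.
\begin{enumerate}
\item[(i)] For all $f\in R$ we have $\Sq^2\Phi(f)\equiv\Phi(Lf)$ modulo $2$.
\item[(ii)] The map $\Phi\colon R^D_k\to H^{2k}(X,\ZZ)$ is surjective.
\item[(iii)] This map is equivariant for $\so(v^\perp_\QQ)$ after tensoring with $\QQ$, and it is a morphism of Hodge structures.
\end{enumerate}
\end{proposition}

\begin{proof}
By the Cartan formula, $\Sq^2$ is a derivation on reductions of integral classes. Thus (i) follows from Lemma \ref{lem:derivations}(i) and Wu's formula $\Sq^2c_k=c_1c_k+(k-1)c_{k+1}$. Part (ii) follows from Theorem \ref{thm:known}(ii), since $R=R^D[\theta]$ and $\Phi(\theta)=0$.

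For (iii), let $\mathfrak a$ be the linear subspace of those $\xi\in\so(v^\perp_\CC)$ for which $\Phi\circ\xi=\varrho(\xi)\circ\Phi$ on $R^D\otimes\CC$. Let $g$ be an isometry of $\Lambda$ fixing $v$. By Theorem \ref{thm:known}(iii) we have $\Phi\circ g=\mu_g\circ\Phi$ on $R^D$. In particular, the ring automorphism $\mu_g$ acts as $g$ on $H^2$, so Theorem \ref{thm:LLV} gives $\mu_g\varrho(\xi)\mu_g^{-1}=\varrho(g\xi g^{-1})$. Hence $\mathfrak a$ is stable under conjugation by $g$. These isometries form a subgroup of finite index in $\mathrm O(v^\perp)$, whose Zariski closure contains the special orthogonal group by Borel's density theorem. So $\mathfrak a$ is an ideal.

By \eqref{eq:Bfield}, the restriction of $\Phi$ to $R^D$ respects the Hodge structures defined by $M$. Therefore $\mathfrak a$ contains the Weil operator of $M$, which is non-zero. As $\so(v^\perp_\CC)$ is simple, $\mathfrak a$ is the whole Lie algebra. It then contains the Weil operator of $X$ as well, which is the last assertion.
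\end{proof}

We denote by $J_k$ the kernel of $\Phi\colon R^D_k\to H^{2k}(X,\ZZ)$. Then $J_{k,\QQ}$ is a representation of $\so(v^\perp_\QQ)$, and in low degrees it is small.

\begin{lemma}\label{lem:kernel}
We have $J_2=0$ if $n\geqslant 4$, $\rk J_3\leqslant 1$ if $n\geqslant 5$, and $\rk J_4\leqslant 24$ if $n\geqslant 6$.
\end{lemma}

\begin{proof}
G\"ottsche's formula \cite{Got90} reads
\[
\sum_{n,k}b_{2k}(S^{[n]})\,s^kz^n=\prod_{j\geqslant 1}\frac{1}{(1-s^{j-1}z^j)(1-s^jz^j)^{22}(1-s^{j+1}z^j)} .
\]
For each $j\geqslant 1$, introduce one variable $\xi_j$ of degree $j$ and size $j+1$, then $22$ variables of degree $j$ and size $j$, and one variable of degree $j+1$ and size $j$. The formula says that $b_{2k}(X)$ is the number of monomials of degree $k$ and size at most $n$. By Lemma \ref{lem:derivations}(iii), the number of all monomials of degree $k$ is $\rk R^D_k$. Hence $\rk J_k$ counts the monomials of degree $k$ and size greater than $n$.

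In degree $2$ no monomial has size greater than $4$. In degree $3$ only $\xi_1^3$ has size greater than $5$. In degree $4$ the monomials of size greater than $6$ are $\xi_1^4$, $\xi_1^2\xi_2$, and the products of $\xi_1^3$ with the other $22$ variables of degree one.
\end{proof}

\subsection{The obstruction}

We can now turn the Steenrod square into an equation in $R$.

\begin{proposition}\label{prop:obstruction}
Let $y\in\Hdg(R^D_k)$, and assume that $\Phi(y)$ is congruent modulo $2$ to an algebraic class on $X$. Then there is an element $f\in R_{k+1}$ such that
\[
Df=ky\qquad\text{and}\qquad f\in\Hdg(R_{k+1,\QQ})+J_{k+1,\QQ}.
\]
\end{proposition}

\begin{proof}
If $i\colon Z\to X$ is a resolution of a subvariety, then the relative Wu formula gives $\Sq^2(i_*1)\equiv i_*(i^*c_1(X)-c_1(Z))$ modulo $2$; see \cite{Kaw77, Ben22}. Hence $\Sq^2\Phi(y)$ is the reduction of an integral Hodge class $z$.

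By Lemma \ref{lem:derivations}(ii) we have $DLy=2ky$, so the element $Ly-2k\theta y$ lies in $R^D_{k+1}$. By Proposition \ref{prop:Phi}(i), its image under $\Phi$ is congruent to $z$ modulo $2$. By Proposition \ref{prop:Phi}(ii) there is a $w\in R^D_{k+1}$ such that
\[
\tilde z=Ly-2k\theta y-2w\in R^D_{k+1}
\]
satisfies $\Phi(\tilde z)=z$. The subspace $J_{k+1,\QQ}$ has an $\so(v^\perp_\QQ)$-stable complement in $R^D_{k+1,\QQ}$. This complement is a Hodge substructure which maps isomorphically to $H^{2k+2}(X,\QQ)$. Therefore $\tilde z$ is the sum of a rational Hodge class and an element of $J_{k+1,\QQ}$.

Now put $f=k\theta y+w$. It is integral, and $Df=ky$. Moreover $2f=Ly-\tilde z$, and $Ly$ is a Hodge class.
\end{proof}

\section{The counterexample in codimension two}\label{sec:two}

\subsection{The class $\gamma_X$}

For $i,j\geqslant 0$ we define Hodge classes
\[
p_{ij}=\sum_l\ch_i(x_l)\ch_j(x_l^*)\in R_{i+j,\QQ}.
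\]
Note that $p_{0j}=\ch_j(v)$. Since $\Lambda$ is even and unimodular, the element $Q=\frac12p_{11}$ lies in $R_2$. From the definition of $D$ we get
\begin{equation}\label{eq:D}
\begin{gathered}
DQ=c_1(v),\qquad Dp_{12}=\ch_2(v)+2Q,\\
Dc_2(x)=\big((x,v)-1\big)\,c_1(x).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:gamma}
The elements
\[
2Q-2\ch_2(v)\qquad\text{and}\qquad\gamma=(r-1)Q-c_2(v)
\]
lie in $\Hdg(R^D_2)$, and $\Phi$ sends them to $c_2(X)$ and $\gamma_X$ respectively. In particular, $\gamma_X$ is an integral Hodge class.
\end{lemma}

\begin{proof}
Both elements are integral Hodge classes, and they are killed by $D$ by \eqref{eq:D}. The classes $c_2(X)$ and $q_X$ are preserved by parallel transport, so we may compute on $M$. By \eqref{eq:tangent},
\[
c_2(X)=-\ch_2(T_X)=\Phi(p_{11}-2p_{02})=\Phi(2Q-2\ch_2(v)).
\]
The decomposition $\Lambda_\QQ=v^\perp_\QQ\oplus\QQ v$ and Theorem \ref{thm:known}(i) give $q_X=\Phi(2Q-c_1(v)^2/r)$. Therefore
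\[
\gamma_X=\Phi\big((r-1)Q-\tfrac12c_1(v)^2+\ch_2(v)\big)=\Phi(\gamma).\qedhere
\]
\end{proof}

\subsection{Integral Hodge classes in $R$}

Let $A\subset R$ be the subring generated by the $c_k(x)$ with $x\in N$. It consists of Hodge classes and is stable under $D$. As $N$ is primitive in $\Lambda$, we have $A=A_\QQ\cap R$.

\begin{lemma}\label{lem:hodge}
Assume that $X$ is Hodge general.
\begin{enumerate}
\item[(i)] We have $\Hdg(R_2)=\ZZ Q\oplus A_2$.
\item[(ii)] Every $f\in\Hdg(R_3)$ can be written as
\[
f=\beta\,p_{12}+c_1(\nu)\,Q+g,
\]
with $\beta\in2\ZZ_{(2)}$, $\nu\in N\otimes\ZZ_{(2)}$ and $g\in A_{3,\QQ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $R_\QQ=A_\QQ\otimes\Sym\big(\bigoplus_{k\geqslant1}T_\QQ\big)$, and the Hodge classes are the invariants of $\mathrm{SO}(T_\QQ)$. Since $\rk T\geqslant13$, the first fundamental theorem of invariant theory shows that, in degrees at most $3$, they are spanned over $A_\QQ$ by $1$ and by the analogues of $p_{11}$ and $p_{12}$ formed with $T$ in place of $\Lambda$. These differ from $p_{11}$ and $p_{12}$ by elements of $A_\QQ$. So both statements hold with rational coefficients, and it remains to bound the denominators.

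Choose $y_1,y_2\in T$ and $y_3\in\Lambda$, and define a ring homomorphism
\[
\psi\colon R\longrightarrow\ZZ[s_1,s_2,s_3],\qquad c(x)\longmapsto\prod_{a=1}^3(1+s_a)^{(x,y_a)},
\]
where the right side is expanded degree by degree. For $i,j,k\geqslant1$ we have
\[
\psi(\ch_k(x))=\sum_a(x,y_a)\frac{s_a^k}{k!},\qquad
\psi(p_{ij})=\sum_{a,b}(y_a,y_b)\frac{s_a^i\,s_b^j}{i!\,j!}.
\]
As $y_1$ and $y_2$ are orthogonal to $N$, the image of $A_\QQ$ lies in $\QQ[s_3]$.

Suppose that $\lambda Q+g$ is integral, with $\lambda\in\QQ$ and $g\in A_{2,\QQ}$. The coefficient of $s_1s_2$ in its image is $\lambda(y_1,y_2)$. By Lemma \ref{lem:lattice} we get $\lambda\in\ZZ$, and then $g\in A_2$. The same coefficient shows that $Q\notin A_\QQ$. This proves (i).

For (ii), we use Lemma \ref{lem:lattice} to choose $y_1$ and $y_2$ with $(y_1,y_2)$ odd. The coefficient of $s_1s_2^2$ in $\psi(f)$ is $\frac12\beta(y_1,y_2)$, so $\beta\in2\ZZ_{(2)}$. The coefficient of $s_1s_2s_3$ is $(\nu,y_3)(y_1,y_2)$. Hence $(\nu,y_3)\in\ZZ_{(2)}$ for all $y_3\in\Lambda$. As $\Lambda$ is unimodular and $N$ is primitive, it follows that $\nu\in N\otimes\ZZ_{(2)}$.
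\end{proof}

\subsection{Non-algebraicity}

Theorem \ref{thm:intro-two} now comes down to a congruence modulo $4$.

\begin{theorem}\label{thm:two}
Let $n\geqslant5$, let $X$ be Hodge general, and assume that $4$ divides $m(X)$. Then $\gamma_X$ is not congruent modulo $2$ to an algebraic class.
\end{theorem}

\begin{proof}
Suppose that it is. By Lemma \ref{lem:kernel}, the representation $J_{3,\QQ}$ has dimension at most one, so it is trivial and consists of Hodge classes. Proposition \ref{prop:obstruction} thus gives an element $f\in\Hdg(R_3)$ with $Df=2\gamma$. Write $f$ as in Lemma \ref{lem:hodge}(ii). By \eqref{eq:D},
\[
Df\equiv\big(2\beta+(\nu,v)\big)Q\qquad\text{and}\qquad 2\gamma\equiv2(r-1)Q\pmod{A_{2,\QQ}}.
\]
Hence
\[
2\beta+(\nu,v)=2(r-1).
\]
We have $2\beta\in4\ZZ_{(2)}$, and Lemma \ref{lem:lattice} gives $(\nu,v)\in m(X)\ZZ_{(2)}\subset4\ZZ_{(2)}$. This is a contradiction, because $r-1$ is odd.
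\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro-general}]
By the local Torelli theorem, the period of a very general $(X,h)$ is not an eigenvector of any non-scalar endomorphism of $h^\perp_\QQ$. So $X$ has Picard number one and is Hodge general. If $d$ is the divisibility of $h$, then the Hodge classes in $H_2(X,\ZZ)$ are generated by $h/d$, which has order $d$ modulo $H^2(X,\ZZ)$. Thus $m(X)=(2n-2)/d$, and this is a multiple of $4$ by assumption.
\end{proof}

\section{Computing $Z^4$ for moduli spaces of sheaves}\label{sec:moduli}

In this section $X=M=M_H(v)$, with $n\geqslant4$, and we write $m=m(M)$. The lattice $N$ is then the algebraic Mukai lattice of $S$, and $T$ is the transcendental lattice of $S$. The assumptions on $S$ in Theorem \ref{thm:intro-moduli} say exactly that $M$ is Hodge general. By Proposition \ref{prop:Phi} and Lemma \ref{lem:kernel}, we may identify $R^D_2$ with $H^4(M,\ZZ)$ as a Hodge structure.

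\subsection{Cycles from twisted sheaves}

\subsubsection{}
The topological twisted line bundle chosen in Subsection \ref{subsec:universal} turns every $\alpha^w$-twisted coherent sheaf into a class in topological $K$-theory. We call the classes in the subgroup so obtained \emph{algebraic of weight $w$}. Weights add under tensor products and change sign under duality. The exterior power $\lambda^j$ and the Adams operation $\Psi^j$ multiply the weight by $j$, and the determinant multiplies it by the rank. The classes $e$ and $e_x$, for $x\in N$, are algebraic of weight one. A class which is algebraic of weight zero has algebraic Chern classes.

We fix $o\in N$ with $(o,v)=m$, and put $\delta=c_1(o)$. Then $N=\ZZ o\oplus N_0$, where $N_0=N\cap v^\perp$ is the N\'eron--Severi lattice of $M$.

\begin{lemma}\label{lem:Aalg}
Every class in $A_2\cap R^D$ is algebraic.
\end{lemma}

\begin{proof}
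Modulo products of two divisor classes, an element of $A_2$ has the form
\[
g=a\,c_2(o)+b\,\delta^2+c_2(h')+\delta\,c_1(h),\qquad a,b\in\ZZ,\quad h,h'\in N_0 .
\]
By \eqref{eq:D} we have $Dg=(a(m-1)+2mb)\,\delta+c_1(mh-h')$. Hence $A_2\cap R^D$ is generated by products of divisor classes, by the classes $mc_2(h)+\delta c_1(h)$, and by the integral elements of $\QQ\kappa$, where
\[
\kappa=c_2(o)-\frac{m-1}{2m}\,\delta^2 .
\]
The latter are the multiples of $2m\kappa$ if $m$ is even, and of $m\kappa$ if $m$ is odd.

The classes $e_h\otimes e_o^\vee$, $e_o\otimes e_o^\vee$ and $e_o^{\otimes m}\otimes(\det e_o)^{-1}$ are algebraic of weight zero. Multiplying Chern characters, and noting that $\ch(o)\exp(-\delta/m)=m-\kappa+\cdots$, we find that their second Chern classes are
\[
mc_2(h)+\delta c_1(h)+\binom m2c_1(h)^2,\qquad 2m\kappa,\qquad m^m\kappa .
\]
This proves the lemma, since $\gcd(2m,m^m)=m$ for odd $m$.
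\end{proof}

\subsubsection{}
To reach the remaining Hodge classes, we take the exterior square of the universal sheaf before pushing it forward to $M$.

\begin{lemma}\label{lem:odd}
If $4$ does not divide $m$, then there is an algebraic class in $R_2^D$ which is congruent modulo $A_{2,\QQ}$ to an odd multiple of $Q$.
\end{lemma}

\begin{proof}
The class $F=\pi_!(\lambda^2e)$ is algebraic of weight two. As $2\lambda^2e=e\otimes e-\Psi^2e$, the Riemann--Roch theorem gives
\begin{equation}\label{eq:F}
\ch(F)=\frac12\int_S\ch(e)^2\td(S)-\frac12\int_S\ch(\Psi^2e)\td(S).
\end{equation}
Here $\ch(e)\sqrt{\td(S)}$ is the image under $\Phi$ of $\sum_lx_l^*\otimes\ch(x_l)$. Substituting this expression in \eqref{eq:F}, we obtain elements $F_k\in R_{k,\QQ}$ with $\Phi(F_k)=\ch_k(F)$. They satisfy $DF_k=2F_{k-1}$, since replacing $\ch(e)$ by $\ch(e)\exp(s)$ multiplies \eqref{eq:F} by $\exp(2s)$.

The second integral involves only the K\"unneth components along $H^0(S)$ and $H^4(S)$, so it contributes elements of $A_\QQ$. In the first integral we decompose $H^*(S,\QQ)=N_\QQ\oplus T_\QQ$. The two summands are orthogonal for the intersection pairing, which agrees with the Mukai pairing on $T$. As $\ch_0$ vanishes on $T$, it follows that
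\[
F_1\in A_{1,\QQ}\qquad\text{and}\qquad F_2\equiv Q\pmod{A_{2,\QQ}}.
\]
Let $j$ be the odd part of $m$, so that $m$ divides $2j$. The class $\Psi^jF\otimes(\det e_o)^{-2j/m}$ is algebraic of weight zero. Its Chern character is the image of $\big(\sum_kj^kF_k\big)\exp(-2j\delta/m)$, which is killed by $D$. Its second Chern class is therefore an element of $R_2^D$ congruent to $-j^2Q$ modulo $A_{2,\QQ}$.
\end{proof}

\begin{theorem}\label{thm:moduli}
Let $M$ be Hodge general, with $n\geqslant4$. If $4$ divides $m$, then $Z^4(M)$ has order two and is generated by $\gamma_M$. Otherwise $Z^4(M)=0$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:hodge}(i), the coefficient of $Q$ defines a homomorphism $\Hdg(R_2^D)\to\ZZ$. Its kernel $A_2\cap R^D$ consists of algebraic classes by Lemma \ref{lem:Aalg}. By Lemma \ref{lem:gamma}, it sends the algebraic class $c_2(M)$ to $2$, and $\gamma_M$ to the odd number $r-1$. So $Z^4(M)$ has order at most two and is generated by $\gamma_M$. If $4$ does not divide $m$, it vanishes by Lemma \ref{lem:odd}. If $4$ divides $m$, then $n$ is odd, so $n\geqslant5$ and Theorem \ref{thm:two} applies.
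\end{proof}

\begin{remark}
For a Hilbert scheme we have $m=1$. Thus, for odd $n\geqslant5$, the class $\gamma_X$ is algebraic on $S^{[n]}$ for very general $S$, but not on the very general deformation of $S^{[n]}$ preserving a polarization of divisibility one.
\end{remark}

\subsection{Compactified Jacobians}

Let $(S,H)$ be a very general polarized $K3$ surface of genus $g\geqslant4$. All curves in $|H|$ are integral. The space $M_s=M_H(0,H,s)$ is their relative compactified Jacobian of degree $g-1+s$. Here $n=g$ and $m=\gcd(2g-2,s)$.

\begin{corollary}\label{cor:jacobian}
The integral Hodge conjecture fails for $M_s$ in codimension two if and only if $g$ is odd and $4$ divides $s$. In that case the unramified cohomology group $H^3_{\mathrm{nr}}(M_s,\ZZ/2)$ is non-zero.
\end{corollary}

\begin{proof}
The first statement is a special case of Theorem \ref{thm:moduli}. For any smooth projective variety, $H^3_{\mathrm{nr}}(-,\ZZ/2)$ surjects onto the $2$-torsion of $Z^4$ by \cite[Th\'eor\`eme 3.7]{CTV12}.
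\end{proof}

\begin{corollary}\label{cor:overQ}
There is a smooth intersection of three quadrics $S\subset\PP^5_\QQ$ such that the $10$-dimensional $\QQ$-variety $M_0=M_H(0,H,0)$ satisfies $Z^4(M_{0,\CC})\cong\ZZ/2$.
\end{corollary}

\begin{proof}
Here $g=5$ and $m=8$. It suffices to find $S$ such that the primitive cohomology of $S_\CC$ has only scalar Hodge endomorphisms. We argue as in \cite{Ter85}. The smooth intersections of three quadrics are parametrized by an open subset $U$ of an affine space over $\QQ$. By Hilbert's irreducibility theorem in the form \cite[Section 10.6]{Ser97}, there is a point of $U(\QQ)$, with fibre $S$, such that $\mathrm{Gal}(\overline\QQ/\QQ)$ and $\pi_1(U)$ have the same image in the automorphism group of $H^2(S_{\overline\QQ},\QQ_2(1))$.

Hodge classes on the square of a $K3$ surface are absolute Hodge classes \cite[I, Theorem 2.11 and II, Proposition 6.26]{DMOS82}. So a Hodge endomorphism of the primitive cohomology of $S_\CC$ is fixed by an open subgroup of the Galois group, and hence by a subgroup of finite index in the geometric monodromy group. By the theorem of the fixed part, it remains a Hodge endomorphism on the very general fibre. It is therefore a scalar.
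\end{proof}

\section{The counterexample in codimension three}\label{sec:three}

In this section $n\geqslant6$, $M=S^{[n]}$ and $v=(1,0,1-n)$. We first prescribe the position of the transcendental lattice over $\ZZ_2$, and then find a variety which realizes it.

\subsection{The Hodge structure}

\subsubsection{}\label{subsubsec:model}
The lattice $H^2(S,\ZZ_2)$ is an orthogonal sum of $11$ hyperbolic planes. We can therefore write
\[
\Lambda\otimes\ZZ_2=(P\oplus P^*)\perp\Lambda'',\qquad v\in\Lambda'',
\]
where $P$ and $P^*$ are isotropic sublattices of $H^2(S,\ZZ_2)$ of rank $5$, dual to each other. Let $h_1,h_2,w_1,w_2,u$ be a basis of $P$, and let $h_1^*,h_2^*,w_1^*,w_2^*,u^*$ be the dual basis of $P^*$.

The vector $d=(1,0,n-1)\in\Lambda''$ satisfies $(d,v)=0$, $(d,d)=-r$ and $v-d\in r\Lambda$. In a sixth hyperbolic plane of $H^2(S,\ZZ_2)$ we choose $d'$ with $(d',d')=r$. We put
\begin{align*}
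a_1&=h_2+2w_1, & b_1&=u^*+2w_1^*,\\
a_2&=h_1+2w_2, & b_2&=u^*+2w_2^*,\\
a_3&=4u-a_1-a_2, & b_3&=u^*,\\
a_4&=d+d', & b_4&=d-d'.
\end{align*}
These vectors are orthogonal to $v$. The only non-zero products among them are $(a_i,b_i)=4$ for $i\leqslant3$, and $(a_4,b_4)=-2r$. Over $\QQ_2$ they thus span four mutually orthogonal hyperbolic planes. The orthogonal complement of these planes is
\begin{equation}\label{eq:N}
\langle h_1,\ h_2,\ 2h_2^*-w_1^*,\ 2h_1^*-w_2^*\rangle\oplus N'',
\end{equation}
where $N''$ is the orthogonal complement of $d$ and $d'$ in $\Lambda''\otimes\QQ_2$.

\begin{lemma}\label{lem:CM}
For a suitable choice of the above data, there is a projective variety $X$ of $K3^{[n]}$ type and of Picard number $15$, with the following property. Over $\QQ_2$, the Hodge group of $\Lambda$ is the torus $\mathbb G_m^4$ whose $i$-th factor acts on $a_i$ with weight $1$, on $b_i$ with weight $-1$, and trivially on $\langle a_i,b_i\rangle^\perp$.
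\end{lemma}

\begin{proof}
The prime $2$ splits completely in the CM field $E=\QQ(\sqrt{-7},\sqrt{17},\sqrt{41})$ of degree $8$. Choose an element $\lambda$ of the maximal real subfield which is positive at exactly one real place, and let $\sigma\colon E\to\CC$ lie over that place. The form $\mathrm{Tr}_{E/\QQ}(\lambda x\bar y)$ on $E$ has signature $(2,6)$. Taking the $\sigma$-eigenline of $E\otimes\CC$ as the period, we obtain a polarized Hodge structure of $K3$ type on $E$. The smallest Hodge substructure containing the period is stable under $E$, so it is all of $E$. Hence this Hodge structure is irreducible, with endomorphism field $E$. As $2$ splits, $E\otimes\QQ_2$ is a sum of four hyperbolic planes, and by Zarhin's theorem the Hodge group becomes the product of their special orthogonal groups.

The space $v^\perp_\QQ$ has signature $(3,20)$, so $E$ embeds isometrically in it by the Hasse--Minkowski theorem. By Witt's theorem there is an isometry $g_2$ of $v^\perp\otimes\QQ_2$ which takes the four planes of $E\otimes\QQ_2$ to the planes $\langle a_i,b_i\rangle$. After composing with a reflection in a vector orthogonal to these planes, we may assume that $\det g_2=1$. We extend all isometries of $v^\perp$ to $\Lambda$ by fixing $v$. By weak approximation, there is a $g\in\mathrm{SO}(v^\perp_\QQ)$ so close to $g_2$ that $gg_2^{-1}$ preserves $\Lambda\otimes\ZZ_2$. We replace $E$ by $gE$, and the data of Paragraph \ref{subsubsec:model} by their images under $gg_2^{-1}$.

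By the surjectivity of the period map \cite[Theorem 8.1]{Huy99}, there is a manifold $X$ of $K3^{[n]}$ type with a parallel transport to $M$ under which its period is that of $E$. Then $T_\QQ=E$, and the N\'eron--Severi lattice of $X$ has signature $(1,14)$. So $X$ is projective by Huybrechts' criterion \cite[Theorem 3.11]{Huy99}.
\end{proof}

\subsubsection{}
From now on $X$ is as in Lemma \ref{lem:CM}, and we abbreviate $c_1(x)$ to $x$. The vectors $a_i$ and $b_i$, together with the four vectors displayed in \eqref{eq:N} and a basis of $N''$, form a basis of $\Lambda\otimes\QQ_2$. The space $\Hdg(R_k)\otimes\QQ_2$ is spanned by those monomials in the $\ch_j$ of these basis vectors which contain, for each $i$, as many factors $\ch_\bullet(a_i)$ as factors $\ch_\bullet(b_i)$. We call such monomials \emph{balanced}.

Both $h_1a_1b_1$ and $h_2a_2b_2$ are balanced, and both are congruent to $h_1h_2u^*$ modulo $2$. Consequently
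\[
\tau=\tfrac12\,(h_1a_1b_1-h_2a_2b_2)
\]
lies in $\Hdg(R^D_3)\otimes\ZZ_2$.

\subsection{Non-algebraicity}

\begin{theorem}\label{thm:three}
For the variety $X$ of Lemma \ref{lem:CM} we have $Z^6(X)\neq0$.
\end{theorem}

\begin{proof}
Suppose that $Z^6(X)=0$. We apply Proposition \ref{prop:obstruction} to a basis of $\Hdg(R_3^D)$ and take a $\ZZ_2$-linear combination. Since $D$ kills $J_4$, this gives elements $f\in\Hdg(R_4)\otimes\QQ_2$ and $f'\in J_4\otimes\QQ_2$ such that
\[
f+f'\in R_4\otimes\ZZ_2\qquad\text{and}\qquad Df=3\tau .
\]
We derive a contradiction in four steps.

\textsc{Step 1.} We pass to a quotient of $R\otimes\ZZ_2$.

Let $\overline R$ be the quotient by the ideal generated by all Chern classes of $u$, $h_1^*$, $h_2^*$, $w_1^*$ and $w_2^*$. These vectors are orthogonal to $v$, so $D$ descends to $\overline R$. Writing $z=u^*$, we have $\overline R=R'\otimes R''$. Here $R'$ is the polynomial ring on the Chern classes of the five vectors
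\[
h_1,\ h_2,\ w_1,\ w_2,\ z,
\]
and $R''$ is the polynomial ring on the Chern classes of a basis of $\Lambda''$. We call the monomials in these generators \emph{Chern monomials}. Such a monomial is \emph{mixed} if it involves at least two of the five vectors.

In $\overline R\otimes\QQ_2$ we have $\ch_k(b_i)=\ch_k(z)$ for $i\leqslant3$, and $\ch_k(a_3)=-\ch_k(a_1)-\ch_k(a_2)$, while the Chern characters of $2h_2^*-w_1^*$ and $2h_1^*-w_2^*$ vanish. The image of $\tau$ is $(h_1w_1-h_2w_2)z$.

\textsc{Step 2.} We claim that every mixed Chern monomial has its coefficient in the image $\bar f$ of $f$ in $\ZZ_2$.

It is enough to show that no mixed monomial occurs in the image of $f'$. By Lemma \ref{lem:kernel}, $J_{4,\QQ}$ is a representation of $\so(v^\perp_\QQ)$ of dimension at most $24$. As $v^\perp$ has rank $23$, it is a sum of trivial and standard representations. By the first fundamental theorem of invariant theory, $f'$ is then a linear combination of elements $I$ and $I\cdot\ch_k(x)$, where $I$ is a polynomial in the $p_{ij}$ and $x\in v^\perp$. In each of the five dual pairs of basis vectors of $P\oplus P^*$ one member has been killed, so the image of $p_{ij}$ lies in $R''\otimes\QQ_2$. Since $\ch_k(x)$ is linear in $x$, it contains no mixed monomial. The claim follows.

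\textsc{Step 3.} We isolate the part of $\bar f$ which lies in $R'\otimes\QQ_2$.

Write $\bar f=f_0+f_1+\cdots$, according to the degree in $R''$, and let $h_1w_1z\cdot\nu$, with $\nu\in\Lambda''\otimes\QQ_2$, be the part of $f_1$ belonging to the Chern monomial $h_1w_1z$. By Step 2 we have $\nu\in\Lambda''$. If a balanced monomial has just one factor from $\Lambda''\otimes\QQ_2$, then this factor is neither $a_4$ nor $b_4$. Hence $\nu\in N''$, and
\[
(\nu,v)=(\nu,v-d)\in2\ZZ_2 .
\]
Let $C$ be the coefficient of $h_1w_1z$ in $Df_0$. Comparing the coefficients of this monomial in the images of $Df$ and $3\tau$, we get $C+(\nu,v)=3$. Thus $C$ is a $2$-adic unit.

\textsc{Step 4.} We show that $C\in2\ZZ_2$.

By Step 1, $f_0$ is a linear combination of monomials in the $\ch_k$ of $a_1,a_2,h_1,h_2,z$, each having as many factors $\ch_\bullet(z)$ as it has factors $\ch_\bullet(a_1)$ and $\ch_\bullet(a_2)$ together. We name six of the coefficients:
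\[
\begin{array}{ll@{\qquad}ll}
\alpha_1: & \ch_2(a_1)\,h_1\,z, & \alpha_2: & \ch_2(a_2)\,h_2\,z,\\[2pt]
\varepsilon_1: & a_1\,h_1\ch_2(z), & \varepsilon_2: & a_2\,h_2\ch_2(z),\\[2pt]
\beta: & a_1\ch_2(h_1)\,z, & \eta: & a_1\,a_2\,z^2 .
\end{array}
\]
Now we expand $f_0$ in Chern monomials, using $a_1=h_2+2w_1$, $a_2=h_1+2w_2$, the linearity of $\ch_k$, and $\ch_2=\frac12c_1^2-c_2$. A Chern monomial which involves three different vectors, one of them $z$, can only come from a monomial with at least three factors. The possibilities are $a_ih_jz$ with one factor replaced by its $\ch_2$, then $a_ih_jh_kz$, and $a_ia_jz^2$. Going through them, we find the following coefficients in $f_0$:
\[
\begin{array}{c|c}
\text{Chern monomial} & \text{coefficient}\\ \hline
h_1w_1^2z & \alpha_1\\
h_2w_2^2z & \alpha_2\\
c_2(h_1)\,h_2z & -\beta-\alpha_2\\
h_1h_2z^2 & \frac12(\varepsilon_1+\varepsilon_2)+\eta\\
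h_2w_2z^2 & \varepsilon_2+2\eta
\end{array}
\]
All five lie in $\ZZ_2$ by Step 2. The first three rows give $\alpha_1,\beta\in\ZZ_2$. Subtracting the last row from twice the fourth gives $\varepsilon_1\in\ZZ_2$.

The Chern monomial $h_1w_1z$ occurs in $Df_0$ only through the term $a_1h_1z$, whose coefficient is $\alpha_1+\beta+\varepsilon_1$. Therefore
\[
C=2(\alpha_1+\beta+\varepsilon_1)\in2\ZZ_2,
\]
which contradicts Step 3.
\end{proof}

Theorem \ref{thm:intro-all} follows from Corollary \ref{cor:intro-general} for $n=5$, and from Theorem \ref{thm:three} for $n\geqslant6$.

\begin{thebibliography}{DMOS82}

\bibitem[AH62]{AH62} M.~F. Atiyah and F.~Hirzebruch, \emph{Analytic cycles on complex manifolds}, Topology \textbf{1} (1962), 25--45.

\bibitem[Ben22]{Ben22} O.~Benoist, \emph{Steenrod operations and algebraic classes}, arXiv:2209.03685.

\bibitem[BO20]{BO20} O.~Benoist and J.~C. Ottem, \emph{Failure of the integral Hodge conjecture for threefolds of Kodaira dimension zero}, Comment. Math. Helv. \textbf{95} (2020), 27--35.

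\bibitem[BLM24]{BLM24} A.~Bojko, W.~Lim and M.~Moreira, \emph{Virasoro constraints for moduli of sheaves and vertex algebras}, Invent. Math. \textbf{236} (2024), 387--476.

\bibitem[CTV12]{CTV12} J.-L. Colliot-Th\'el\`ene and C.~Voisin, \emph{Cohomologie non ramifi\'ee et conjecture de Hodge enti\`ere}, Duke Math. J. \textbf{161} (2012), 735--801.

\bibitem[DMOS82]{DMOS82} P.~Deligne, J.~S. Milne, A.~Ogus and K.-y. Shih, \emph{Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem[EGFS25]{EGFS25} P.~Engel, O.~de Gaay Fortman and S.~Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[G\"ot90]{Got90} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990), 193--207.

\bibitem[GKLR22]{GKLR22} M.~Green, Y.-J. Kim, R.~Laza and C.~Robles, \emph{The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. \textbf{382} (2022), 1517--1590.

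\bibitem[Hot22]{Hot22} J.~Hotchkiss, \emph{Hodge theory of twisted derived categories and the period-index problem}, preprint, 2022.

\bibitem[Huy99]{Huy99} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113; erratum, ibid. \textbf{152} (2003), 209--212.

\bibitem[Kaw77]{Kaw77} S.~Kawai, \emph{A note on Steenrod reduced powers of algebraic cocycles}, in: Complex analysis and algebraic geometry, Iwanami Shoten, Tokyo, 1977.

\bibitem[Kol92]{Kol92} J.~Koll\'ar, \emph{Trento examples}, in: Classification of irregular varieties, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem[LL97]{LL97} E.~Looijenga and V.~A. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. \textbf{129} (1997), 361--412.

\bibitem[Mar07]{Mar07} E.~Markman, \emph{Integral generators for the cohomology ring of moduli spaces of sheaves over Poisson surfaces}, Adv. Math. \textbf{208} (2007), 622--646.

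\bibitem[Mar08]{Mar08} E.~Markman, \emph{On the monodromy of moduli spaces of sheaves on $K3$ surfaces}, J. Algebraic Geom. \textbf{17} (2008), 29--99.

\bibitem[Mar10]{Mar10} E.~Markman, \emph{Integral constraints on the monodromy group of the hyperk\"ahler resolution of a symmetric product of a $K3$ surface}, Internat. J. Math. \textbf{21} (2010), 169--223.

\bibitem[Mar20]{Mar20} E.~Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, J. Algebraic Geom. \textbf{29} (2020), 199--245.

\bibitem[MO20]{MO20} G.~Mongardi and J.~C. Ottem, \emph{Curve classes on irreducible holomorphic symplectic varieties}, Commun. Contemp. Math. \textbf{22} (2020), 1950078.

\bibitem[O'G97]{OG97} K.~G. O'Grady, \emph{The weight-two Hodge structure of moduli spaces of sheaves on a $K3$ surface}, J. Algebraic Geom. \textbf{6} (1997), 599--644.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

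\bibitem[She16]{She16} M.~Shen, \emph{Hyperk\"ahler manifolds of Jacobian type}, J. Reine Angew. Math. \textbf{712} (2016), 189--223.

\bibitem[Ter85]{Ter85} T.~Terasoma, \emph{Complete intersections with middle Picard number $1$ defined over $\QQ$}, Math. Z. \textbf{189} (1985), 289--296.

\bibitem[Ver96]{Ver96} M.~Verbitsky, \emph{Cohomology of compact hyper-K\"ahler manifolds and its applications}, Geom. Funct. Anal. \textbf{6} (1996), 601--611.

\bibitem[Voi06]{Voi06} C.~Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, 2006, 43--73.

\bibitem[Yos01]{Yos01} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. \textbf{321} (2001), 817--884.

\bibitem[Zar83]{Zar83} Yu.~G. Zarhin, \emph{Hodge groups of $K3$ surfaces}, J. Reine Angew. Math. \textbf{341} (1983), 193--220.

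\end{thebibliography}

\end{document}
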